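\documentclass[11pt,reqno]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}\newcommand{\Pb}{\mathbb P}\newcommand{\N}{\mathrm N}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}\newcommand{\bq}{\mathbf q}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\wdt}{wd}
\numberwithin{equation}{section}
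\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem*{thmprime}{Theorem 1.3$'$}
\theoremstyle{remark}\newtheorem{claim}[subsubsection]{Claim}
\newtheoremstyle{para}{9pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}\newtheorem{pp}[subsection]{}

\begin{document}
\title{Quadratic twists of rank one for elliptic curves with surjective mod $2$ representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elliptic curve $E$ over a number field $K$ is expected to have infinitely many quadratic twists of Mordell--Weil rank one, unless the parity of the $2$-Selmer rank forbids this. Over an arbitrary $K$, Koymans and Pagano have shown this for generic curves with full rational $2$-torsion by using simultaneous prime values of linear forms. We prove it for every $K$ and every $E$ with $\Gal(K(E[2])/K)\cong S_3$, and our twists have trivial $\Sha[2^\infty]$. The proof uses no prime values of polynomials. We bound the Selmer group without knowing the residue symbols between the large primes of the twist, and we then alter the symbols between auxiliary small primes. Consequently, every nonintegral $j\in K$ outside a thin set is the $j$-invariant of an elliptic curve whose group of $K$-points is infinite cyclic.
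\end{abstract}
\maketitle

\section{Introduction}

Let $E\colon y^2=f(x)$ be an elliptic curve over a number field $K$, and for $d\in K^\times$ let $E^d\colon dy^2=f(x)$ be its quadratic twist. Descent gives the exact sequence
\begin{equation}\label{descent}
0\to E^d(K)/2E^d(K)\to \Sel_2(E^d/K)\to \Sha(E^d/K)[2]\to 0 .
\end{equation}
If $\Sha(E^d/K)[2^\infty]$ is finite, then by the Cassels--Tate pairing the last term has even dimension, so $\rk E^d(K)$ has the same parity as
\[
r_2(E^d):=\dim_{\F_2}\Sel_2(E^d/K)-\dim_{\F_2}E(K)[2].
\]
Goldfeld's conjecture, as extended to number fields in \cite[\S7]{KMR13}, predicts that almost all twists have the smallest rank that this parity allows. A much weaker prediction is

\begin{conj}\label{conj}
If $r_2(E^d)$ is odd for some $d$, then $\rk E^d(K)=1$ for infinitely many $d\in K^\times/K^{\times2}$.
\end{conj}

For $K=\Q$ this follows from modularity, the nonvanishing theorem of \cite{BFH90}, and the work of Gross--Zagier and Kolyvagin; see \cite{OAI26} for Goldfeld's conjecture itself. Over a general $K$ there are no Heegner points. Mazur and Rubin \cite{MR10} and Smith \cite{Smi22} produce many twists of Selmer rank one, but to conclude that these have a point of infinite order one has to assume something about $\Sha$. Koymans and Pagano have obtained the following unconditional result.

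\begin{thm}[{\cite[Theorem 1.3]{KP25}}]\label{KP}
Conjecture \ref{conj} holds if $E[2]\subset E(K)$ and $E$ is $3$-generic, a condition that requires sufficiently many suitable primes of split multiplicative reduction.
\end{thm}

For a typical elliptic curve, however, the cubic $f$ has Galois group $S_3$. Our purpose is to prove Conjecture \ref{conj} for all such curves.

\begin{thm}[Theorem \ref{done}]\label{main}
Suppose that $\Gal(K(E[2])/K)\cong S_3$ and that $r_2(E^{d_0})$ is odd for some $d_0$. Then there are infinitely many $d\in K^\times/K^{\times2}$ with
\[
E^d(K)\cong\Z\qquad\text{and}\qquad \Sha(E^d/K)[2^\infty]=0 .
\]
\end{thm}

By \eqref{descent}, the hypothesis on $d_0$ is necessary. The proof allows local conditions, so it gives the more precise

\begin{thmprime}
In Theorem \ref{main} one may require that $d/d_0$ be a square at every place in a given finite set.
\end{thmprime}

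We do not treat curves with a rational $2$-torsion point or with a cyclic cubic $2$-division field.

\bigskip\noindent{\large\it Implications for curves with a given $j$-invariant}\medskip

The parity of $r_2(E^d)$ can be independent of $d$ only if $K$ is totally imaginary and $E$ has potentially good reduction everywhere (see \cite[\S9]{MR10} and \cite{DD11}). Since $\rk E(K(\sqrt d))=\rk E(K)+\rk E^d(K)$, we obtain

\begin{cor}
Suppose that $\Gal(K(E[2])/K)\cong S_3$, and that $K$ has a real place or $j(E)$ is not integral. Then $E^d(K)\cong\Z$ for infinitely many twists, and the rank of $E$ grows by exactly one in infinitely many quadratic extensions of $K$.
\end{cor}

Hilbert's irreducibility theorem then gives

\begin{cor}
For every nonintegral $j\in K$ outside a thin set there are infinitely many elliptic curves $E/K$ with $j(E)=j$ and $E(K)\cong\Z$.
\end{cor}

\bigskip\noindent{\large\it The strategy of proof of Theorem \ref{main}}\medskip

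The twists that have a point are given by the values of the binary quartic $w^4f(x/w)$. If $f$ splits, Kai's theorem on linear patterns of primes \cite{Kai23} lets one prescribe the factorization of such a value, and this is how Theorem \ref{KP} is proved. No such theorem is available for irreducible $f$, so we leave the factorization unknown.

\begin{pp}[The three steps]\label{steps}
The Selmer group is the kernel of a matrix of residue symbols between the primes of $d$. We force $d$ to be divisible by many auxiliary primes, and we argue as follows.
\begin{enumerate}[label=(\alph*)]
\item Suppose that the block of the auxiliary primes has a radical of exactly the right dimension, and that this radical pairs with the remaining primes with maximal rank. Then the Selmer rank is at most one, whatever the symbols between the remaining primes are (Proposition \ref{crit}).
\item If the auxiliary block is zero, then the pairing has maximal rank with positive probability (Proposition \ref{good} and Theorem \ref{kernel}), but the radical is far too large.
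\item The symbols in the auxiliary block can be changed one at a time, with almost no effect on the probability of the data needed in (a) (Proposition \ref{switch}). This cuts the radical down to the right size.
\end{enumerate}
Steps (b) and (c) take place in a three-variable family in which $d$ is a product of five factors (Lemma \ref{identity}). Each factor is preserved by many translations or by many rotations of the variables, so an arbitrary function of one factor can be removed by the Cauchy--Schwarz inequality.
\end{pp}

\begin{pp}[Earlier work]
The plan of running a descent inside a family with a built-in point, after twisting by auxiliary primes, is that of Koymans and Pagano. Related arguments give non-isotrivial families of small rank \cite{Zyw25}, \cite{Zyw26} and Jacobians of rank one \cite{KM25}. All of these rest on prime values of linear forms; over $\Q$, Achenjang and Woo \cite{AW26} can allow one quadratic factor as well. Our treatment of local conditions comes from \cite{MR10}, \cite{PR12}, and \cite{KMR13}. The removal of a function of a binary quadratic form by multiplications in a quadratic ring, followed by Gowers' Cauchy--Schwarz argument, goes back to K\'atai's criterion as used by Frantzikinakis and Host \cite{FH17}; compare also \cite{GS24}. Lemma \ref{LS} is Linnik's way of using the large sieve.
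\end{pp}

\begin{pp}[The contents of the paper]
Step (a) is carried out in \S\ref{S2}. We study the auxiliary primes in \S\ref{S3} and set up the family of twists in \S\ref{S4}. Step (b) is completed in \S\ref{S5}. In \S\ref{S6} we carry out step (c) and deduce Theorems \ref{main} and \ref{main}$'$.
\end{pp}

\begin{pp}[Conventions]\label{conv}
We write $k=[K:\Q]$ and $\cO=\cO_K$. A \emph{prime} is a finite place of $K$ unless we say otherwise. For an ideal $\fa$, we write $\N\fa$ for its absolute norm and $\omega(\fa)$ for its number of prime factors. We fix a $\Z$-basis of $\cO$ and let $[T]$ be the set of elements whose coordinates are at most $T$ in absolute value. Implied constants may depend on $K$, $E$, and the data of \S\ref{setup}. The letter $\eta$ denotes a small positive constant, which we decrease when necessary.

We use three standard facts about lattices. The successive minima of an ideal $\fa$ are all $\asymp \N\fa^{1/k}$. A lattice with successive minima $\lambda_j$ has $\asymp\prod_j(1+T/\lambda_j)$ points of length at most $T$. If its last minimum is $\lambda$, then each of its cosets has $(1+O(\lambda/r))$ times the expected number of points in a convex body that contains a ball of radius $r\ge\lambda$.
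\end{pp}

\section{A bound for the Selmer group}\label{S2}

After normalizing the local conditions at the bad places (Lemma \ref{base}), we prove the bound announced in \S\ref{steps}~(a).

\begin{pp}[The setup]\label{setup}
From now on $E$ and $d_0$ are as in Theorem \ref{main}. We write $f=x^3+ax+b$ with $a,b\in\cO$, and we set $\Delta=-4a^3-27b^2$, $L=K[x]/(f)$, and $M=E[2]=E^d[2]$. Let $S$ be a finite set of places that contains the set given in Theorem \ref{main}$'$, the archimedean places, the primes dividing $6\Delta$, those dividing $a$ if $a\ne0$, and those at which $d_0$ has odd valuation. We also put in $S$ all primes of norm at most a constant $z_0=z_0(k)$, which is chosen in the proof of Proposition \ref{good}.

For $v\in S$ set $d_v=d_0$. We call $d\in K^\times$ \emph{admissible} if $d\in d_vK_v^{\times2}$ for all $v\in S$, and we let $\Sigma(d)$ be the set of primes outside $S$ at which $d$ has odd valuation. The \emph{width} of a prime $p\notin S$ is $\wdt(p)=\dim M^{\mathrm{Frob}_p}$. It is $0$, $1$, or $2$ according as $f$ has $0$, $1$, or $3$ roots modulo $p$. These cases have densities $\frac13$, $\frac12$, $\frac16$, and $\wdt(p)=1$ if and only if $\Delta$ is not a square modulo $p$.
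\end{pp}

\begin{pp}[Local conditions]\label{local}
Let $W_v(d)\subset H^1(K_v,M)$ be the Kummer image of $E^d(K_v)$. We use the following known facts.
\begin{enumerate}[label=(\alph*)]
\item The local Tate pairings $\langle\ ,\ \rangle_v$ come from quadratic forms whose sum vanishes on $H^1(K,M)$, and for which every $W_v(d)$ is Lagrangian \cite[\S4]{PR12}, \cite[Lemma 5.2]{KMR13}.
\item For $p\notin S$ one has $\dim H^1(K_p,M)=2\wdt(p)$. If $p\notin\Sigma(d)$, then $W_p(d)=H^1_{\rm ur}$. If $p\in\Sigma(d)$, then $W_p(d)\cap H^1_{\rm ur}=0$ \cite[Lemma 2.11]{MR10}. If $\wdt(p)=1$, there is only one Lagrangian other than $H^1_{\rm ur}$ \cite[Lemma 3.7]{KMR13}.
\item For two systems of Lagrangian local conditions $W_v$ and $W'_v$, the dimensions of the Selmer groups differ by $\sum_v\dim W_v/(W_v\cap W_v')$ modulo $2$ \cite[Theorem 3.9]{KMR13}.
\end{enumerate}
Let $\cH\subset H^1(K,M)$ consist of the classes that lie in $W_v(d_v)$ for every $v\in S$. For a set $P$ of primes outside $S$, let $\cH_P\subset\cH$ consist of those that are unramified outside $S\cup P$.
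\end{pp}

\begin{pp}[Classes as characters]\label{chars}
One has $H^1(K,M)=\ker(L^\times/L^{\times2}\to K^\times/K^{\times2})$, the map being the norm. Thus a class $y$ determines, and is determined by, a quadratic Hecke character $\chi_y$ of $L$. The character $\chi_\Delta$ of $L(\sqrt\Delta)/L$ is not of this form, because $\Delta^3$ is not a square in $K$. The primes $q$ of width $1$ correspond to the primes $\mathfrak q$ of $L$ of relative degree one, not above $S$, with $\chi_\Delta(\mathfrak q)=-1$; we write $\chi_y(q)=\chi_y(\mathfrak q)$. If $y$ is unramified at $q$, we let $y(q)\in H^1_{\rm ur}(K_q,M)=\F_2$ be its localization, so that $\chi_y(q)=(-1)^{y(q)}$.
\end{pp}

\begin{lemma}\label{base}
After adding finitely many primes $q$ to $S$, with suitable $d_q$, we may assume that $\cH_\emptyset=0$ and that $\sum_{p\in\Sigma(d)}\wdt(p)$ is odd for every admissible $d$.
\end{lemma}

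\begin{proof}
For admissible $d$, \S\ref{local} gives
\begin{equation}\label{par}
r_2(E^d)\equiv\dim\cH_\emptyset+\textstyle\sum_{p\in\Sigma(d)}\wdt(p)\bmod2 .
\end{equation}
By Hilbert reciprocity the parity of the last sum is determined by $\prod_{v\in S}(\Delta,d_v)_v$. Since $d_0$ is admissible, $r_2(E^d)$ is odd for all admissible $d$, and this persists when we impose more conditions on $d$.

If $0\neq y\in\cH_\emptyset$, then \S\ref{chars} and Chebotarev's theorem give a prime $q\notin S$ of width $1$ with $y(q)=1$. Add $q$ to $S$, with $d_q$ a uniformizer. By reciprocity, a class in the new $\cH_\emptyset$ is orthogonal to $y$ at $q$. It is therefore unramified at $q$, and hence trivial at $q$. Thus $\cH_\emptyset$ has become strictly smaller. We repeat this until $\cH_\emptyset=0$, and then apply \eqref{par} again.
\end{proof}

\begin{pp}[The graph of a set of primes]\label{graph}
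We fix $S$ as in Lemma \ref{base}. By Poitou--Tate duality, $\cH_P\to\bigoplus_{p\in P}H^1(K_p,M)/H^1_{\rm ur}$ is now an isomorphism. Hence
\[
\cH=\textstyle\bigoplus_{p\notin S}\cH_p,\qquad\dim\cH_p=\wdt(p).
\]
For $y\in\cH$ let $\fc_y$ be the product of the primes outside $S$ at which $y$ ramifies, and set $\|y\|=\N\fc_y$. If $\wdt(q)=1$, let $c_q$ generate $\cH_q$. By \S\ref{local}~(a) its localization at $q$ is isotropic, so it spans $W_q(d)$ whenever $q\in\Sigma(d)$. Reciprocity gives
\begin{equation}\label{recip}
y(q)=\textstyle\sum_{p\in P}\langle y,c_q\rangle_p\qquad\text{for } y\in\cH_P,\ q\notin P .
\end{equation}
In particular, $[q,q']:=c_q(q')$ is symmetric in distinct primes $q,q'$ of width $1$. We regard a set of such primes as a graph, joining $q$ and $q'$ when $[q,q']=1$.
\end{pp}

\begin{prop}\label{crit}
Let $d$ be admissible, with $\Sigma(d)=I\sqcup J\sqcup P$, where $I\cup J$ consists of primes of width $1$. Suppose that the edges of the graph on $I\cup J$ form a perfect matching of $J$. Let $s_I\colon\cH_P\to\F_2^I$ be the map $y\mapsto(y(q))_{q\in I}$. Then
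\[
\dim\Sel_2(E^d/K)\le\dim\ker s_I+\dim\coker s_I .
\]
\end{prop}

\begin{proof}
Write a Selmer class as $y=y_P+\sum_{q\in I\cup J}\eps_qc_q$ with $y_P\in\cH_P$. At $q\in I\cup J$ the class $y-\eps_qc_q$ lies in $W_q(d)\cap H^1_{\rm ur}=0$. For $q\in I$ this says that $y_P(q)=0$, so $y_P\in\ker s_I$.

Suppose that $y_P=0$. The conditions at $J$ then give $\eps_q=0$ for all $q\in J$. Moreover, $y$ is unramified, and hence trivial, at every $p\in P$. By \eqref{recip}, the vector $(\eps_q)_{q\in I}$ is orthogonal to the image of $s_I$.
\end{proof}

\section{The auxiliary primes}\label{S3}

In this section we show that the graph on a random tuple of auxiliary primes behaves like a random graph (Corollary \ref{count}), and that few classes vanish at all of these primes (Lemma \ref{Xi}).

\begin{pp}[Parameters]\label{param}
Let $t$ be an even integer tending to infinity, and set
\[
Z=e^{\sqrt t},\qquad Y=e^{t^4},\qquad X=e^{t^{10}},\qquad B=X^{1/k},\qquad B_1=Be^{-t^8}.
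\]
A quantity is \emph{negligible} if it is $O_A(t^{-A})$ for every $A$, and \emph{significant} if it is at least $t^{-O(1)}$. A nonnegative quantity that is not negligible is significant along a sequence of values of $t$, to which we tacitly pass.

For $1\le\nu\le3t$ let $\cQ_\nu$ be the set of primes of width $1$ with norm in $(2^\nu Y,2^{\nu+1}Y]$. The \emph{side} of $\nu$ is the $i(\nu)\in\{1,2,3\}$ with $i(\nu)\equiv\nu\bmod3$. For $\bq=(q_\nu)\in\prod\cQ_\nu$, let $\Gamma(\bq)$ be its graph, viewed as a graph on the indices $\nu$. We call $\bq$ \emph{null} if $\Gamma(\bq)$ has no edges. We also write $\bq$ for the ideal $\prod q_\nu$, and we set $s(y)=(y(q_\nu))_\nu\in\F_2^{3t}$ if $\fc_y$ is prime to $\bq$.
\end{pp}

\begin{lemma}\label{LS}
Let $\beta\colon\cQ_\nu\to[-1,1]$, $0<\delta<1$, and $2\le C\le X^{10}$. The number of $y\in\cH$ with $\|y\|\le C$ and $|\Ex_{q\in\cQ_\nu}\beta(q)\chi_y(q)|\ge\delta$ is at most $(t/\delta)^{O(1+t^{-4}\log C)}$.
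\end{lemma}

\begin{proof}
There are $C^{O(1)}$ classes with $\|y\|\le C$, and the conductors of their characters have norm $C^{O(1)}$. Counting ideals of $L$ in ray classes gives $\sum_{\N\fa\le T}\chi_y(\fa)\chi_{y'}(\fa)\ll C^{O(1)}T^{1-1/(3k)}$ for $y\ne y'$. By duality, there is a constant $A$ such that
\[
\sum_{\|y\|\le C}\Big|\sum_{\N\fa\le T}\alpha_\fa\chi_y(\fa)\Big|^2\ll T\sum_\fa|\alpha_\fa|^2\qquad\text{for } T\ge C^A .
\]
Apply this to the $r$-th power of $\sum_q\beta(q)\chi_y(q)$, with $r=\lceil A\log C/\log Y\rceil\le t^7$ and $T=(2^{\nu+1}Y)^r$. Here $\sum|\alpha_\fa|^2\le r!\,(\#\cQ_\nu)^r$ and $\#\cQ_\nu\gg2^\nu Y/t^4$. The number in question is therefore $O(rt^4/\delta^2)^r$.
\end{proof}

\begin{cor}\label{count}
Let the $q_\nu\in\cQ_\nu$ be independent and uniformly distributed.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $\nu\ne\nu'$ and $|\beta|,|\beta'|\le1$ are real, then $|\Ex\,\beta(q_\nu)\beta'(q_{\nu'})(-1)^{[q_\nu,q_{\nu'}]}|\le Y^{-\eta}$.
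\item Let $\Gamma$ be a graph on a set of $n$ indices, and for these indices let $\cA_\nu\subset\cQ_\nu$ have density $\alpha_\nu$. The probability that the corresponding $q_\nu$ lie in the $\cA_\nu$ and have graph $\Gamma$ is $2^{-\binom n2}\prod\alpha_\nu+O(Y^{-\eta})$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), apply Lemma \ref{LS} to the classes $c_{q'}$ with $q'\in\cQ_{\nu'}$, taking $C=Y^2$ and $\delta=Y^{-2\eta}$. For (b), expand the indicator of $\Gamma$ in characters. In each nontrivial term pick an edge that occurs, fix all the other primes, and apply (a).
\end{proof}

\begin{lemma}\label{Xi}
Let $\Xi(\bq)$ be the sum of $36^{\omega(\fc_y)}/\|y\|$ over the nonzero $y\in\cH$ such that $\|y\|\le X^{10}$, $\fc_y$ is prime to $\bq$, and $s(y)=0$. The mean of $\Xi(\bq)$ over null tuples is negligible.
\end{lemma}

\begin{proof}
Call $y\neq0$ exceptional if $|\Ex_{q\in\cQ_\nu}\chi_y(q)|\ge\frac12$ for some $\nu$. If $y$ is not exceptional, then $s(y)=0$ with probability at most $(3/4)^{3t}+Y^{-\eta/2}$, by Corollary \ref{count}~(b). The total weight of all $y$ is $(\log X)^{O(1)}=t^{O(1)}$, so these $y$ contribute negligibly.

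The weight of $y$ is $O(\|y\|^{-1/2})$, and by Lemma \ref{LS} there are at most $t^{O(1)}C^{1/4}$ exceptional $y$ with $\|y\|\le C$. It remains to see that for each fixed $A$ and large $t$ there are none with $\|y\|\le t^A$. The Siegel--Walfisz theorem over $L$ \cite{Gol70} gives $\sum_{\N\mathfrak q\le T}\chi(\mathfrak q)=o(T/\log T)$, uniformly for nontrivial ray class characters whose conductor has norm at most a fixed power of $\log T$. We apply it to $\chi_y$ and $\chi_y\chi_\Delta$, which are nontrivial by \S\ref{chars}.
\end{proof}

\section{A family of twists with a rational point}\label{S4}

We introduce the family and its symmetries, and then show that a positive proportion of its members have a convenient factorization (Proposition \ref{good}). Set
\[
V=\{u\in\cO^3:u_1+u_2+u_3=0\},\quad e(u)=u_1u_2+u_1u_3+u_2u_3,\quad F(x,w)=x^3+axw^2+bw^3 .
\]
For $(u,w)\in V\times\cO$ set
\[
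G_0=w,\qquad G_i=F(u_i,w)\ \ (i=1,2,3),\qquad G_4=e(u)-aw^2,\qquad d=G_0G_1G_2G_3G_4 .
\]

\begin{lemma}\label{identity}
If $d\ne0$, then $E^d(K)\ne0$.
\end{lemma}

\begin{proof}
Let $\theta\in L$ be a root of $f$, and set $x_i=u_i/w$. Since $\sum x_i=0$ and $\theta^3=-a\theta-b$,
\[
(x_1-\theta)(x_2-\theta)(x_3-\theta)=(x_1x_2x_3+b)-(G_4/w^2)\theta=(G_4/w^2)(x-\theta)
\]
for some $x\in K$. Taking norms gives $f(x)\in dK^{\times2}$.
\end{proof}

\begin{pp}[Local conditions on $(u,w)$]
If $u_1u_2u_3e(u)\ne0$ and $w$ is small in $K_v$, then $d$ has the square class of $wu_1u_2u_3e(u)$, which can be anything. Hence there are an ideal $\fm$ supported on $S$, a residue class modulo $\fm$, and a nonempty open cone $\mathcal U\subset(V\times\cO)\otimes_\Z\mathbb R$, such that $d$ is nonzero and admissible whenever $(u,w)$ lies in this class and in $\mathcal U$. We fix a closed cube $\mathcal C\subset\mathcal U$.
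\end{pp}

\begin{pp}[Rotations]
Let $\zeta$ be a primitive cube root of unity. The ring $\Z[\zeta]$ acts $\cO$-linearly on $V$, with $\zeta$ permuting the coordinates cyclically, and $e(\sigma z)=|\sigma|^2e(z)$. Choose $t^6$ rational primes $\ell\equiv1\bmod3$ in $[t^8,t^9]$, and set $D=\prod\ell^2\le e^{t^7}$. There are at least $2^{t^6}$ pairwise nonassociate $\sigma$ with $|\sigma|^2=D$. By the pigeonhole principle, we find among them a set $\cR$ of size $\gg2^{t^6}$ and an element $\sigma_0\in\cR$ such that
\[
\sigma\equiv\sigma_0\bmod\N\fm\qquad\text{and}\qquad(\sigma/\sigma_0)\,\mathcal C\subset\mathcal U\qquad\text{for all }\sigma\in\cR,
\]
where $\sigma/\sigma_0$ acts on the coordinate $u$ only.
\end{pp}

\begin{pp}[The probability spaces]\label{space}
Let $\Omega$ be the set of $(\sigma,z,w)\in\cR\times V\times\cO$ such that $(\sigma_0z,w)$ lies in $B\mathcal C$ and in our class modulo $\fm$. We always put $u=\sigma z$, so that $d$ is admissible on $\Omega$. Note that $G_0$ and $G_4=De(z)-aw^2$ do not depend on $\sigma$.

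For a tuple $\bq$, possibly with some entries omitted, let $\Omega_\bq\subset\Omega$ be defined by the conditions $q_\nu\mid G_{i(\nu)}$, and let $\Pb_\bq$ be the uniform measure on it. Since $q_\nu$ has width $1$, each condition is a single linear congruence. For fixed $\sigma$, the pair $(z,w)$ thus runs through a lattice coset of index $X^{o(1)}$, inside a convex body that contains a ball of radius $B^{1-o(1)}$. By \S\ref{conv}, the following hold with relative error $O(X^{-\eta})$.
\begin{enumerate}[label=(\alph*)]
\item The pair $(\sigma,w)$ is uniformly distributed in its range.
\item Given $\sigma$, and subject to the imposed congruences, $(z,w)$ is uniformly distributed modulo any ideal of norm at most $X^{0.9}$. So is $z$, given $(\sigma,w)$. For ideals prime to $D$ we may replace $z$ by $u$.
\end{enumerate}
Also, $u$ and $w$ have size $O(B)$, and each value of $(u,w)$ has probability at most $X^{-3+o(1)}$.
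\end{pp}

\begin{pp}[Two forms of the Cauchy--Schwarz inequality]\label{CS}
In this paragraph all functions take values in $[-1,1]$. Set $n=\N(\fm\bq)=e^{O(t^5)}$. The set of $(z,w)$ with $(\sigma,z,w)\in\Omega_\bq$ depends only on $\sigma\bmod n$. All but a proportion $O(1/Y)$ of the elements of $\cR$ lie in classes modulo $n$ that contain at least $Y$ of them. Applying Cauchy--Schwarz with the average over such a class inside, we find that for any $\psi$ and $\Phi$ there are distinct $\sigma\equiv\sigma'\bmod n$ in $\cR$ with
\begin{equation}\label{CS1}
\big|\Ex_{\Omega_\bq}\psi(z,w)\Phi(\sigma,z,w)\big|^2\le\Ex_{z,w}\Phi(\sigma,z,w)\Phi(\sigma',z,w)+O(1/Y).
\end{equation}

Let $L_1,L_2,L_3$ be the coordinates of $\sigma z$, and $L_4,L_5,L_6$ those of $\sigma'z$. These are linear forms in $(z_1,z_2)$ over $\Z$. They are pairwise nonproportional, because no two of the six numbers $\zeta^j\sigma$, $\zeta^j\sigma'$ have a rational ratio. Set
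\begin{equation}\label{m}
m=nD\textstyle\prod_{j<j'}|\det(L_j,L_{j'})|=e^{O(t^7)} .
\end{equation}
Let $R\subset\{1,\dots,6\}$, and for $j\in R$ let $v_j\in n\Z^2$ be a vector of size $e^{O(t^7)}$ with $L_j(v_j)=0$. Replacing $z$ by $z+\sum h_jv_j$ with $h_j\in[B_1]$ changes its distribution by $O(1/Y)$ in total variation. One application of Cauchy--Schwarz for each $h_j$ therefore gives
\begin{equation}\label{CS2}
\Big|\Ex_{z,w}\Psi(z,w)\prod_{j\in R}f_j(L_jz,w)\Big|^{2^{\#R}}
\le\Ex\prod_{\eps\in\{0,1\}^R}\Psi\Big(z+\sum_{j\in R}h_j^{\eps_j}v_j,\,w\Big)+O(1/Y),
\end{equation}
where the $h_j^0,h_j^1\in[B_1]$ are independent and uniform.
\end{pp}

\begin{pp}[Good triples]\label{gooddef}
Let $P_i$ be the set of primes outside $S\cup\bigcup_\nu\cQ_\nu$ at which $G_i$ has odd valuation; it depends only on $G_i$. With a large constant $C_0$, we call an element of $\Omega_\bq$ \emph{good} if
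\begin{enumerate}[label=(G\arabic*)]
\item for every $\nu$, the factor $G_{i(\nu)}$ has exactly one prime divisor in $\cQ_\nu$, counted with multiplicity, and the other $G_i$ have none;
\item no prime in $P_i$ divides $D$ or any $G_j$ with $j\ne i$;
\item $\#P_i\le C_0\log t$ for every $i$;
\item $P_1$ contains a prime $\pi$ of width $1$ with $\N\pi\ge X^{1.6}$;
\item the product of the primes of width $0$ that divide $G_4$ has norm at least $X^{0.8}$.
\end{enumerate}
\end{pp}

\begin{prop}\label{good}
One has $\Pb_\bq(\text{good})\gg1$, uniformly in $\bq\in\prod\cQ_\nu$.
\end{prop}

\begin{proof}
We first show that (G4) and (G5) hold together with probability at least an absolute constant $c>0$.

Let $X^{1.6}\le T\le X^{1.7}$. For $\pi$ of width $1$ with $T\le\N\pi<2T$, the pairs $(x,w)$ with $\pi\mid F(x,w)$ form a lattice of index $\N\pi$ in $\cO^2$. A nonzero pair of size at most $B$ lies in $O(1)$ of these lattices. So for small fixed $\eps>0$, all but $O(T^{1-2k\eps})$ of them have first minimum at least $T^{1/(2k)-\eps}$. By Minkowski's theorem these have last minimum at most $B^{0.9}$, and for them \S\ref{conv} gives $\Pb_\bq(\pi\mid G_1)\sim1/\N\pi$. As $\N G_1\ll X^3$, these events are disjoint and $\pi^2\nmid G_1$. Hence (G4) has probability at least $\frac12\log\frac{17}{16}-o(1)$.

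Condition (G4) depends only on $(u_1,w)$. As a polynomial in $u_2$, the factor $-G_4$ is monic and quadratic, with discriminant $-3u_1^2-4aw^2$. Consider the primes $p$ of width $0$ with $X^{0.1}\le\N p\le X^{0.11}$. The discriminant is a nonzero square modulo $p$ with probability at least $\frac12-o(1)$. (If $a=0$, this holds because $\Delta=-27b^2$ is a square modulo $p$.) These events are asymptotically pairwise independent. By Chebyshev's inequality, with probability $1-o(1)$ the primes for which they occur satisfy $\sum1/\N p\ge\lambda:=\frac17\log1.1$.

Fix $(\sigma,u_1,w)$ with this property. Then $u_2$ runs through a coset of an ideal dividing $\fm D\bq$, inside a convex body. Outside an event of probability $o(1)$, this body contains a ball of radius $B^{0.99}$. The expected number of sets of eight of our primes $p$ that all divide $G_4$ is then at least $(2\lambda)^8/8!-o(1)$. The actual number never exceeds $\binom{20}8$, because $\N G_4\ll X^2$. This bounds the conditional probability of (G5) from below, and so gives $c$.

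It remains to show that (G1)--(G3) fail with total probability less than $c/2$. By \S\ref{space}~(b), condition (G1) fails with probability $O(t/\log Y)$. The expectation of $\#P_i$ is $O(\log\log X)=O(\log t)$, so Markov's inequality handles (G3) if $C_0$ is large.

For (G2), a prime $p\mid D$ lies in some $P_i$ with probability $O(1/\N p)$; for $G_4$ with $a=0$ we use here that $D$ is a square. These primes contribute $O(t^{-2})$. A prime $p\nmid D\bq$ outside $S$ with $\N p\le X^{0.1}$ divides two of the $G_i$ with probability $O(\N p^{-2})$, with an absolute constant. These primes contribute $O(k/z_0)$, and we choose $z_0$ so that this is less than $c/8$. Finally, for fixed $(u_i,w)$ there are $O(1)$ primes of norm greater than $X^{0.1}$ that divide $G_0G_i$. Each of the other three factors is, up to sign, a monic polynomial in the remaining coordinate. So $O(X^{2.9})$ pairs $(u,w)$ have two factors with such a prime in common, and their probability is $o(1)$.
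\end{proof}

\section{Classes that vanish at the auxiliary primes}\label{S5}

For a good triple set $P=\bigsqcup_iP_i$. We show in Theorem \ref{kernel} that $s$ is nearly injective on $\cH_P$. A class in its kernel gives a relation between five functions, one for each $G_i$. Lemma \ref{BSG} will show that the functions in such a relation take some values very often, and Lemma \ref{level} limits how this can happen.

\begin{lemma}\label{BSG}
Fix $r\ge1$. Let $\psi$ be a function from a subset of $[T]$ to an $\F_2$-vector space. Suppose that for at least $\delta T^{k(r+1)}$ tuples $(x,h_1,\dots,h_r)$ the function $\psi$ is defined at all $2^r$ points $x+\sum\eps_jh_j$, $\eps\in\{0,1\}^r$, and its values there sum to zero. Then $\psi$ has a fiber of size $\gg\delta^{O(1)}T^k$. The constants depend only on $k$ and $r$.
\end{lemma}

\begin{proof}
The case $r=1$ is clear. If $r=2$, the graph of $\psi$ has $O(T^k)$ points and at least $\delta T^{3k}$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite[\S\S2.5, 6.5]{TV06}, it has a subset $A$ with $\#A\gg\delta^{O(1)}T^k$ and $\#(A+A+A)\ll\delta^{-O(1)}\#A$. The set $\{2\alpha:\alpha\in A\}$ has $\#A$ elements, all with second coordinate zero. Its translates by elements of $A$ with different second coordinates are disjoint subsets of $A+A+A$. Hence only $O(\delta^{-O(1)})$ values of $\psi$ occur on $A$.

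Let $r>2$. For $\gg\delta T^{k(r-2)}$ choices of $(h_3,\dots,h_r)$, the case $r=2$ applies to the iterated difference of $\psi$ in these directions. The pairs of points in the resulting fibers show that $\psi$ satisfies the hypothesis for $r-1$, with a constant $\gg\delta^{O(1)}$ in place of $\delta$.
\end{proof}

\begin{lemma}\label{level}
Fix $\bq$, $\sigma$, and a positive integer $m=e^{O(t^7)}$ divisible by $\fm D\bq$. Choose $(z,w)$ according to $\Pb_\bq$, and independently choose $h\in V$ with $h_1,h_2$ uniform in $[2B_1]$. Let $G_i'$ be the value of $G_i$ at $(u+mh,w)$. Let $(i,\alpha)$ be $(1,1.41)$ or $(4,1.21)$. Consider the event that there are $y,y'\in\cH$ such that $\fc_y\fc_{y'}$ is prime to $wD\bq$ and
\[
\fc_y\mid G_i,\qquad\fc_{y'}\mid G_i',\qquad Z<\|y\|\le X^\alpha,\qquad\|y'\|\le X^\alpha,\qquad s(y)=s(y').
\]
Its probability is at most $t^{O(1)}\Xi(\bq)$ plus a negligible quantity.
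\end{lemma}

\begin{proof}
Let $\fc,\fc'$ be squarefree ideals of norm at most $X^\alpha$, prime to $S$ and to $D\bq$. We claim that, up to errors whose sum over all $\fc,\fc'$ is $O(X^{-\eta})$,
\begin{equation}\label{dens}
\Pb\big(\fc\mid G_i,\ \fc'\mid G_i',\ (\fc\fc',w)=1\big)\ll3^{\omega(\fc)+\omega(\fc')}\,\frac{\N(\fc,\fc',m)}{\N\fc\,\N\fc'} .
\end{equation}

Suppose that $i=1$. The event is covered by at most $3^{\omega(\fc)+\omega(\fc')}$ events of the form $(u_1,u_1+mh_1,w)\in\Lambda$. Here $\Lambda\subset\cO^3$ is the lattice of $(x,x',w)$ with $x\equiv\rho w\bmod\fc$ and $x'\equiv\rho'w\bmod\fc'$, for roots $\rho,\rho'$ of $f$. Fix a small $\eps>0$. If the last minimum of $\Lambda$ is at most $B^{1-\eps}$, then by \S\ref{conv} the probability is asymptotic to the product of the local densities, which is at most $\N(\fc,\fc',m)/\N\fc\,\N\fc'$.

For any other $\Lambda$, the number of its points of size $O(B)$ is $\ll B^{\eps}B^{2\eps(3k-1)}$ times the number of its points of size at most $B^{1-2\eps}$. By the divisor bound, a triple with $F(x,w)F(x',w)\ne0$ lies in $X^{o(1)}$ lattices. The triples with $w=xx'=0$ give $X^{2.82+o(1)}$ incidences in all. So these lattices together have
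\[
\ll B^{(6k-1)\eps}\big(X^{3+o(1)}B^{-6k\eps}+X^{2.82+o(1)}\big)\ll X^{3-\eta}
\]
points of size $O(B)$. Each point has probability at most $X^{-3+o(1)}$, and \eqref{dens} follows.

Suppose that $i=4$, and fix $w$. Each prime $p$ dividing both $\fc\fc'$ and $m$ imposes on $u\bmod m$ a condition of density at most $2/\N p$. We fix $u\bmod m$ and then average first over $h$ and next over $u$. It thus suffices to prove the following for $\fc$ prime to $mw$ and any $u^0$: on a cube of side $T\ge B_1$ in $V$, the proportion of $h$ with $e(u^0+mh)\equiv aw^2\bmod\fc$ is $O(2^{\omega(\fc)}/\N\fc)$.

If $a\ne0$, this congruence defines a smooth conic modulo each $p\mid\fc$. The sum of an additive character over the conic is at most $2\N p$ in absolute value. For a nontrivial character it is a Kloosterman sum up to a factor of modulus one, so it is at most $2\N p^{1/2}$ by Weil's bound. We apply Poisson summation to a majorant of the cube whose Fourier transform is supported in a ball of radius $O(1/T)$. For $\mathfrak g\mid\fc$, there are $O(\N\mathfrak g^2/T^{2k})$ nonzero frequencies in this ball whose character has conductor $\mathfrak g$. The proportion is therefore
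\[
\ll\frac{2^{\omega(\fc)}}{\N\fc}\Big(1+\sum_{\mathfrak g\mid\fc}\frac{\N\mathfrak g^{3/2}}{T^{2k}}\Big)\ll\frac{2^{\omega(\fc)}}{\N\fc},
\]
since $\frac32\cdot1.21<2$. If $a=0$, the solutions lie in at most $2^{\omega(\fc)}$ cosets of lattices on which $e\equiv0\bmod\fc$. In this case $-3$ is not a square in $K$, so $e$ is anisotropic. These lattices therefore have first minimum $\gg\N\fc^{1/(2k)}$, and we get the same bound. This proves \eqref{dens}.

We now sum \eqref{dens} over $y$ and $y'$, noting that at most $3^{\omega(\fc)}=X^{o(1)}$ classes have $\fc_y=\fc$. Fix $y''=y+y'\neq0$, and bound the fraction in \eqref{dens} by $1/\N\,\mathrm{lcm}(\fc,\fc')$. The sum over $y$ is then bounded by an Euler product, with factors $36/\N p$ for $p\mid\fc_{y''}$ and $1+27/\N p$ for the other $p$ of norm at most $X^2$. Since $s(y'')=0$, the pairs $y\ne y'$ contribute at most $t^{O(1)}\Xi(\bq)$. With $\gamma=1/\log t$, the pairs $y=y'$ contribute
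\[
\ll Z^{-\gamma}\prod_{p\nmid m}(1+27\,\N p^{\gamma-2})\prod_{p\mid m}(1+27\,\N p^{\gamma-1}).
\]
This is at most $Z^{-\gamma}t^{O(1)}$, because $m$ has at most $t^8$ prime factors. It is therefore negligible.
\end{proof}

\begin{thm}\label{kernel}
Choose a null tuple $\bq$ uniformly, and then an element of $\Omega_\bq$ uniformly. The probability that it is good and that $\dim\ker(s|_{\cH_P})\ge2$ is negligible.
\end{thm}

\begin{proof}
Since $\dim\cH_\pi=1$, a kernel of dimension at least $2$ contains a nonzero $y$ that is unramified at the prime $\pi$ of (G4). Write $y=y_0+\dots+y_4$ with $y_i\in\cH_{P_i}$. By (G4) and (G5),
\begin{equation}\label{sizes}
\|y_1\|\le X^{1.41}\qquad\text{and}\qquad\|y_4\|\le X^{1.21}.
\end{equation}
List each $\cH_{P_i}$ in an order that depends only on $P_i$. By (G3) the lists have length $t^{O(1)}$, so we may fix the positions of the $y_i$ in them. Then $y_i$ is a partially defined function of $G_i$. We have to show that the event
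\[
\cB=\{\text{good, \eqref{sizes} holds, } y\ne0,\ s(y)=0\}
\]
has negligible probability.

\begin{claim}\label{A}
The part $\cB'$ of $\cB$ on which $\max(\|y_1\|,\|y_4\|)>Z$ has negligible probability.
\end{claim}

\begin{proof}
Suppose not. By Lemma \ref{Xi} and Markov's inequality, we may fix $\bq$ such that $\Xi(\bq)$ is negligible and $\Pb_\bq(\cB')$ is significant. By \eqref{CS1}, there are $\sigma\ne\sigma'$ and a set $\cA$ of pairs $(z,w)$, of significant density $\delta$, such that $(\sigma,z,w)$ and $(\sigma',z,w)$ both lie in $\cB'$. Let $m$ be as in \eqref{m}. For $j=1,2,3$, let $\psi_j(x,w)=\psi_{j+3}(x,w)$ be the value of $s(y_j)$ at $G_j=F(x,w)$. The two triples have the same $y_0$ and $y_4$, so
\begin{equation}\label{six}
\textstyle\sum_{j=1}^6\psi_j(L_jz,w)=0\qquad\text{on }\cA .
\end{equation}

Let $A$ be a large constant. Call $(x,w)$ \emph{$j$-popular} if $\psi_j(x+mh,w)=\psi_j(x,w)$ for at least $t^{-A}B_1^k$ elements $h\in[10B_1]$. Suppose that for some $j\le3$ the pair $(L_jz,w)$ is not $j$-popular on a subset of $\cA$ of density at least $\delta/6$. Let $\psi$ be the restriction of $\psi_j$ to the pairs that are not $j$-popular. We detect \eqref{six} by averaging over the characters $\xi$ of $\F_2^{3t}$, with $\xi$ of an undefined value taken to be $0$. We apply \eqref{CS2} with $\Psi=\xi(\psi(L_jz,w))$ and with $R$ the set of the five indices $j'\ne j$. By \eqref{m} we can choose the $v_{j'}$ with $L_j(v_{j'})=m$. Averaging over $\xi$, we find that with significant probability $\psi(\,\cdot\,,w)$ is defined at the $32$ points $L_jz+m\sum h_{j'}^{\eps_{j'}}$ and its values there sum to zero.

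For some $(z,w)$, Lemma \ref{BSG} now gives $t^{-O(1)}B_1^k$ points of $L_jz+m[5B_1]$ on which $\psi(\,\cdot\,,w)$ is constant. The exponent does not depend on $A$, so for large $A$ these points are $j$-popular. This is absurd. Hence there is a subset $\cA'\subset\cA$ of density at least $\delta/2$ on which, with $u=\sigma z$, the pair $(u_j,w)$ is $j$-popular for each $j=1,2,3$.

Choose $(u^*,w)=(\sigma z,w)$ at random, and consider the grid of points $u^*+mh$ with $h\in V$ and $h_1,h_2\in[B_1]$. Since $nD\mid m$, each fixed translation by $mh$ changes the distribution of $(u^*,w)$ by $O(1/Y)$. On the points of the grid that come from $\cA'$, each of $\psi_1,\psi_2,\psi_3$ takes $O(t^A)$ values, by popularity. By Cauchy--Schwarz, with significant probability two independent points of the grid both come from $\cA'$ and have the same $s(y_1)$, $s(y_2)$, and $s(y_3)$. They have the same $y_0$, so they also have the same $s(y_4)$. Up to an error $O(1/Y)$, their joint distribution is bounded by a constant times that of $(u,u+mh)$ in Lemma \ref{level}. In view of (G2) and \eqref{sizes}, this contradicts that lemma.
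\end{proof}

\begin{claim}\label{B}
The part of $\cB\setminus\cB'$ on which $\max(\|y_2\|,\|y_3\|)>Y$ has negligible probability.
\end{claim}

\begin{proof}
We treat $\|y_3\|>Y$; for the other case one exchanges the indices $2$ and $3$. Write $\bq=(\bq',\bq'')$, where $\bq''$ consists of the $t$ entries of side $2$, and let $s''$ be the corresponding part of $s$. Given $\bq'$, the tuple $\bq''$ is a uniformly chosen null tuple in $\prod\cQ'_\nu$, where $\cQ'_\nu\subset\cQ_\nu$ consists of the primes joined to no entry of $\bq'$. The probability that some $\cQ_\nu'$ has density less than $2^{-10t^2}$ is $\ll t\,2^{-10t^2}2^{\binom{3t}2}$, which is negligible. We fix a $\bq'$ for which this does not happen.

We also fix $\sigma$, $w$, and the class of $(u_2,u_3)$ modulo $\fm D\bq'$. The probability of these data is asymptotically independent of $\bq''$. At the cost of a constant factor, we enlarge the range of $(u_2,u_3)$ to a product of two cubes of side $O(B)$. Then $u_3$ is independent of $(u_2,\bq'')$.

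For $y'\in\cH$ with $\|y'\|>Y$ and $\fc_{y'}$ prime to $D$, let $\mu(y')$ be the probability that $y_3=y'$. Put $\mu(y')=0$ for other $y'$. Since $\fc_{y_3}\mid G_3$ and $\N G_3\ll X^3$,
\[
\mu(y')\ll3^{\omega(\fc_{y'})}\big(\|y'\|^{-1}+X^{-0.9}\big)\ll\|y'\|^{-1/4}.
\]
Fix $y''$ in the support of $\mu$. By Lemma \ref{LS} with $\delta=2^{-10t^2-1}$, for $C\ge Y$ at most $C^{1/8}$ classes $y'$ in the support have $\|y'\|\le C$ and agree with $y''$ on more than three quarters of some $\cQ'_\nu$. Their total mass is $O(Y^{-1/8})$. For every other $y'$, Corollary \ref{count}~(b) shows that $s''(y')=s''(y'')$ with probability at most $(3/4)^t+Y^{-\eta/2}$. Therefore
\[
\Ex_{\bq''}\sum_\tau\mu(s''=\tau)^2\le e^{-t/4},\qquad\text{and so}\qquad\Ex_{\bq''}\max_\tau\mu(s''=\tau)\le e^{-t/8}.
\]
On $\cB\setminus\cB'$ we have $s''(y_3)=s''(y_0+y_2)+s''(y_1+y_4)$ with $\|y_1+y_4\|\le Z^2$. So $s''(y_3)$ lies in a set of $Z^{O(1)}$ vectors that does not depend on $u_3$. The probability in question is thus $\ll Z^{O(1)}e^{-t/8}$.
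\end{proof}

On the rest of $\cB$ we have $\|y_i\|\le Y$ for $1\le i\le4$. Fix $y$ and one of the $5^{\omega(\fc_y)}$ factorizations $\fc_y=\fc_0\cdots\fc_4$, with $\N\fc_i\le Y$ for $i\geq1$ and $\fc_y$ prime to $D\bq$. Since $w\ne0$, \S\ref{space}~(a) gives $\Pb_\bq(\fc_0\mid w)\ll1/\N\fc_0$. Given $w$, by \S\ref{space}~(b) the conditions $\fc_i\mid G_i$ for $i\ge1$ hold with probability $\ll3^{\omega(\fc_y)}/\N(\fc_1\cdots\fc_4)$. The rest of $\cB$ therefore has $\Pb_\bq$-probability $O(\Xi(\bq))$, and Lemma \ref{Xi} finishes the proof.
\end{proof}

\section{Changing the graph of the auxiliary primes}\label{S6}

The information that Proposition \ref{crit} requires can be expressed by separate conditions on the five factors $G_i$. We show that such conditions cannot detect an edge between auxiliary primes on different sides, and this completes the proof.

\begin{pp}[Fixing the data]\label{data}
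By Proposition \ref{good} and Theorem \ref{kernel}, with probability $\gg1$ a null tuple and a triple for it are such that the triple is good and $\dim\ker(s|_{\cH_P})\le1$. In that case $\Sigma(d)=P\sqcup\{q_\nu\}_\nu$. Since $t$ is even, Lemma \ref{base} shows that $\dim\cH_P$ is odd. We can thus choose a set $I$ of indices, of even size $\dim\cH_P-1=O(\log t)$, such that
\begin{equation}\label{onto}
s_I\colon\textstyle\bigoplus_{i=0}^4\cH_{P_i}\to\F_2^I\quad\text{is surjective and has a kernel of dimension }1 .
\end{equation}
Let $A_i$ be the matrix of $s_I$ on $\cH_{P_i}$, in a basis that depends only on $P_i$. There are $e^{O(t)}$ possibilities for $(I,A_0,\dots,A_4)$, and we fix the most likely one. Let $J$ be the complement of $I$ in $\{1,\dots,3t\}$.

For an arbitrary tuple $\bq$, let $\cE\subset\Omega$ be the event that (G1) holds and that $s_I$ has matrix $A_i$ on $\cH_{P_i}$ for every $i$. It implies \eqref{onto}, the sum there being external. Its indicator has the form $\prod_{i=0}^4f_i(G_i)$, and it depends on $\bq$ only through $(q_\nu)_{\nu\in I}$. For a graph $\Gamma$ on $\{1,\dots,3t\}$ set
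\[
\Theta(\Gamma)=\Ex_{\bq\in\prod\cQ_\nu}\ 1_{\Gamma(\bq)=\Gamma}\ \Pb_\bq(\cE).
\]
By our choice of data and Corollary \ref{count}~(b), the graph without edges satisfies
\begin{equation}\label{start}
\Theta(\emptyset)\ge e^{-5t^2}.
\end{equation}
\end{pp}

\begin{prop}\label{switch}
Suppose that $\Gamma$ and $\Gamma'$ differ in one edge $\{\nu,\nu'\}\subset J$, and that $i(\nu)\ne i(\nu')$. Then $|\Theta(\Gamma)-\Theta(\Gamma')|\le Y^{-\eta}$.
\end{prop}

\begin{proof}
The argument is the same for any two sides, so let $i(\nu)=1$ and $i(\nu')=2$. Fix the tuple $\bq^-$ of the other $3t-2$ primes, with the graph prescribed by $\Gamma$. For $q\in\cQ_\nu$ put $\beta(q)=\N q/\#\cQ_\nu$ if $q$ is joined to $\bq^-$ as $\Gamma$ prescribes, and put $\beta(q)=0$ otherwise. Define $\beta'$ on $\cQ_{\nu'}$ in the same way, and set
\[
g(x,x',w)=\sum_{\substack{q\in\cQ_\nu\\q\mid F(x,w)}}\ \sum_{\substack{q'\in\cQ_{\nu'}\\q'\mid F(x',w)}}\beta(q)\beta'(q')(-1)^{[q,q']}.
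\]
For $w\ne0$ and arguments of size $O(B)$, this sum has $t^{O(1)}$ terms, each of size $t^{O(1)}$. By \S\ref{space}~(b), adding $q$ and $q'$ to $\bq^-$ divides the size of $\Omega_{\bq^-}$ by $(1+O(X^{-\eta}))\N q\,\N q'$. So it suffices to save a power of $Y$ in
\[
\Ex_{\Omega_{\bq^-}}\ g(u_1,u_2,w)\textstyle\prod_{i=0}^4f_i(G_i).
\]

We remove $f_0$ and $f_4$ by \eqref{CS1}. We then remove the six remaining copies of the $f_i$ by \eqref{CS2}, with $R=\{1,\dots,6\}$ and $\Psi$ proportional to $g(L_1z,L_2z,w)g(L_4z,L_5z,w)$. We choose the $v_j$ so that $L_{j'}(v_j)=\pm n\det(L_j,L_{j'})$, which divides $m$ for $j'\ne j$. It now suffices to save a power of $Y$ in
\begin{equation}\label{cube}
\Ex\prod_{\eps\in\{0,1\}^6}g(\ell_{1,\eps},\ell_{2,\eps},w)\,g(\ell_{4,\eps},\ell_{5,\eps},w),\qquad\ell_{j,\eps}=L_j\Big(z+\sum_{j'}h_{j'}^{\eps_{j'}}v_{j'}\Big).
\end{equation}
As linear forms in $z$ and the $h$'s, two of the $\ell_{j,\eps}$ coincide only if they have the same $j$ and their $\eps$'s agree outside the $j$-th coordinate. Two distinct forms are linearly independent modulo every prime that does not divide $m$.

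Fix $w$ and expand \eqref{cube} as a sum over tuples of $256$ primes, each attached to one of the forms. We discard the terms in which a prime divides $m$ or is attached to two distinct forms. Their total is at most $t^{O(1)}$ times the probability that some prime of $\cQ_\nu\cup\cQ_{\nu'}$ divides $F(\ell,w)$ for two distinct forms $\ell$, or divides $m$ and one $F(\ell,w)$. This is $O(t^{O(1)}/Y)$.

In each remaining term, the divisibility conditions have probability $(1+O(X^{-\eta}))\prod1/\N q$, the product being over the distinct primes that occur. We sort these terms by the pattern of equalities among the primes; there are $O(1)$ patterns. Each pattern gives an average, over independent primes, of a product of signs $(-1)^{[q,q']}$ and of weights of size $t^{O(1)}$, subject to the primes being distinct and prime to $m$.

Choose one factor $g$ in \eqref{cube}, with primes $q$ and $q'$. No other factor involves both of its forms, so the symbol $[q,q']$ occurs exactly once. When all the other primes are fixed, the rest of the term is a function of $q$ times a function of $q'$. By Corollary \ref{count}~(a), the average is $O(t^{O(1)}Y^{-\eta})$.
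\end{proof}

\begin{thm}\label{done}
There are infinitely many classes of admissible $d$ in $K^\times/K^{\times2}$ with $E^d(K)\cong\Z$ and $\Sha(E^d/K)[2^\infty]=0$. In particular, Theorems \ref{main} and \ref{main}$'$ hold.
\end{thm}

\begin{proof}
The set $J$ has even size, and it has $t-O(\log t)$ elements on each of the three sides. It therefore has a perfect matching $\Gamma$ in which every edge joins two different sides. Adding the edges one at a time, we get from \eqref{start} and Proposition \ref{switch} that
\[
\Theta(\Gamma)\ge e^{-5t^2}-2t\,e^{-\eta t^4}>0
\]
for large $t$. So there are a tuple $\bq$ with graph $\Gamma$ and a triple in $\Omega_\bq\cap\cE$. The corresponding $d$ is admissible. By (G1), $\Sigma(d)=P\sqcup\{q_\nu\}_\nu$, where $P$ is now the set of primes that lie in an odd number of the $P_i$.

The map \eqref{onto} factors through the sum map $\bigoplus_i\cH_{P_i}\to\cH$. If the latter is injective, then its image is $\cH_P$, so $s_I|_{\cH_P}$ is surjective with a kernel of dimension $1$. Otherwise its kernel is the whole kernel of \eqref{onto}. In that case exactly one prime $p$ of positive width lies in more than one $P_i$; it has width $1$ and lies in exactly two of them. Then $s_I$ is bijective on $\cH_P\oplus\cH_p$, so $s_I|_{\cH_P}$ is injective with a cokernel of dimension $1$. In both cases Proposition \ref{crit} gives
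\[
\dim\Sel_2(E^d/K)\le1 .
\]

Since $\Sigma(d)$ contains primes of norm greater than $Y$, we obtain infinitely many classes $d$ as $t$ grows. By Northcott's theorem, $E$ has only finitely many torsion points of degree at most $2$ over $K$. As $E(K)[2]=0$, the group $E^d(K)$ is therefore torsion-free for all but finitely many classes. It is nonzero by Lemma \ref{identity}. The sequence \eqref{descent} now shows that $E^d(K)\cong\Z$ and $\Sha(E^d/K)[2]=0$.
\end{proof}

\end{document}
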